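\documentclass[11pt]{article}
\usepackage{mathpazo}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage[linktocpage=true]{hyperref}
\hypersetup{colorlinks=true,linkcolor=black,citecolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Open Question}

\newcommand{\closest}{\mbox{{\sc Closest Pair}}\xspace}
\newcommand{\bcp}{\mbox{{\sc BCP}}\xspace}
\newcommand{\outlier}{\mbox{{\sc Outlier}}}
\newcommand{\near}{\mbox{{\sc Near}}}
\newcommand{\search}{\mbox{{\sc Search}}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\textbf{Beating Hashing for Approximate Closest Pair via\\ Near-Orthogonal Point-Sets}}
\author{Claude}
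\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Data-dependent hashing finds a $c$-approximate closest pair among $n$ points of an $L^p$-metric, $1\le p\le 2$, in time $n^{1+1/(2c^p-1)+o(1)}$, and this exponent is optimal in the standard models of hashing. Faster worst-case algorithms were known only for $c$ below an unspecified constant close to $1$. We give a polynomially faster algorithm whenever $c^p<\omega/(2\omega-3)$, where $\omega$ is the matrix multiplication exponent. With the recent bound $\omega\le 9/4$, this covers every $c<3/2$ in the Hamming and rectilinear metrics and every $c<\sqrt{3/2}$ in the Euclidean metric, for both the monochromatic and the bichromatic problem.
The algorithm comes from a reduction that holds for every $c>1$: to beat hashing on all inputs, it suffices to beat it at detecting one correlated pair between two otherwise near-orthogonal point-sets.
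\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}
\label{sec:intro}

We study how fast one can approximate the closest pair of a high-dimensional point-set. In \closest, the input is a set of $n$ points in a $d$-dimensional $L^p$-metric. A \emph{$c$-approximation} is a pair of distinct points whose distance is at most $c$ times the minimum. In the bichromatic version, \bcp, each point is red or blue and only red-blue pairs count.

David, Karthik, and Laekhanukit \cite{DKL18} proved that \closest needs nearly quadratic time for $p>2$ and $d=\omega(\log n)$, assuming the Orthogonal Vectors Hypothesis (OVH). They explained why their polar-pair gadgets do not reach $L^0$, $L^1$ and $L^2$, and they suggested that better algorithms might exist there. For these metrics the benchmark is locality-sensitive hashing. Throughout, $p\in[1,2]\cup\{0\}$, where $L^0$ is the Hamming metric, and
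\[
\bar p=\max\{p,1\},\qquad \rho_p(c)=\frac{1}{2c^{\bar p}-1}.
\]
The data-dependent hashing of Andoni and Razenshteyn \cite{AR15} gives a $c$-approximation to both problems in time $d\cdot n^{1+\rho_p(c)+o(1)}$. The exponent $\rho_p(c)$ is optimal in the known formalizations of data-dependent hashing \cite{AR16,ALRW17}.

Matrix multiplication is known to beat hashing in two situations. One is the limit $c\to1$ \cite{Val15,ACW16}. The other is the \emph{light bulb problem}, where the input is random except for one planted pair, and its variants where all but a few pairs are promised to be nearly orthogonal \cite{Val15,KKK18,Alm19,AZ23}. For worst-case inputs and a concrete factor such as $c=1.2$, we know of no improvement over hashing. We give one.

\subsection{Our Results and Contributions}
\label{sec:results}

The conceptual part of this paper is a reduction from arbitrary inputs to near-orthogonal ones, described in subsection~\ref{sec:conceptual}. The faster algorithms that follow from it are stated in subsection~\ref{sec:algorithms}. We say that a problem \emph{has exponent $E$} if a randomized algorithm solves it in time $n^{E+o(1)}d^{O(1)}$.

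\subsubsection{Connection between \bcp and Outlier Detection}
\label{sec:conceptual}

The following promise problem is a worst-case form of the light bulb problem.

\begin{definition}[Outlier Detection]
Let $0<\tau<\kappa<1$. In $\outlier(\kappa,\tau)$, we are given two lists $A,B$ of at most $n$ unit vectors in $\reals^d$. With probability at least $2/3$, we must
\begin{itemize}
\item accept if $\ip ab\ge\kappa$ for some $a\in A$ and $b\in B$, and
\item reject if $|\ip ab|\le\tau$ for all $a\in A$ and $b\in B$.
\end{itemize}
\end{definition}

As $\tau\to0$, the hashing exponent of this problem tends to $2/(1+\kappa)$, which equals $1+\rho_p(c)$ when $\kappa=1-c^{-\bar p}$. We show that this special case is the only obstacle to a faster algorithm.

\begin{theorem}
\label{thm:reduction}
Let $p\in[1,2]\cup\{0\}$, $c>1$ and $\kappa=1-c^{-\bar p}$. Suppose that, for some constant $\tau>0$, however small, $\outlier(\kappa,\tau)$ has exponent less than $2/(1+\kappa)$. Then there is $\gamma>0$ such that $c$-approximate \closest and $c$-approximate \bcp in the $L^p$-metric can be solved with high probability in time
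\[
\widetilde O\big(nd+n^{1+\rho_p(c)-\gamma}\big).
\]
Conversely, suppose that $c$-approximate \bcp in $L^2$ has exponent less than $1+\rho_2(c)$. Then for every $\kappa'>1-c^{-2}$ close enough to $1-c^{-2}$, there is $\tau>0$ such that $\outlier(\kappa',\tau)$ has exponent less than $2/(1+\kappa')$.
\end{theorem}

Here is the idea. After an embedding into the unit sphere, we must find a pair with inner product above $\beta$ whenever some pair has inner product at least $\alpha$. The approximation factor corresponds to the \emph{relative gap} $(\alpha-\beta)/(1-\beta)$, which is about $\kappa$.

If $\beta$ is bounded away from $0$, then $\alpha$ is bounded away from $\kappa$, and hashing is strictly faster than its worst-case bound on any part of the input that has no dense clusters. Dense clusters are removed by projecting out their centers. A projection almost preserves the relative gap, but it may bring $\beta$ down to $0$. So $\beta\approx0$ is the only case in which hashing is tight.

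In that case the pairs we must avoid have inner product at most about $0$. This is not yet an instance of $\outlier$, because many inner products may be very negative, and these ruin the algebraic algorithms. Here hashing helps in a second way: a spherical cap almost never contains a negatively correlated pair. We hash until the buckets have size $n^{\delta}$, for a small constant $\delta$. Nearly all the remaining work then consists of near-orthogonal instances, and we hand those to the faster algorithm.

\subsubsection{Faster Algorithms for Approximate Closest Pair}
\label{sec:algorithms}

For small $\tau$, matrix multiplication solves $\outlier(\kappa,\tau)$ with exponent arbitrarily close to $2\omega/3$ \cite{KKK18}. Together with Theorem~\ref{thm:reduction}, this gives our main result.

\begin{theorem}
\label{thm:main}
Let $p\in[1,2]\cup\{0\}$, and let $c>1$ satisfy
\[
c^{\bar p}<\frac{\omega}{2\omega-3}.
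\]
Then there is $\gamma=\gamma(c,p)>0$ such that $c$-approximate \closest and $c$-approximate \bcp in the $d$-dimensional $L^p$-metric can be solved with high probability in time
\[
\widetilde O\big(nd+n^{1+\rho_p(c)-\gamma}\big).
\]
The same time suffices for a batch of near neighbor queries: given $r>0$, one can report a blue point within distance $cr$ for every red point that has one within distance $r$.
\end{theorem}

With the bound $\omega\le9/4$ from the recent preprint \cite{OAI26}, the theorem applies whenever $c^{\bar p}<3/2$. With the published bound $\omega<2.372$ \cite{ADVXXZ25}, it applies whenever $c^{\bar p}\le1.36$. If $\omega=2$, it applies whenever $c^{\bar p}<2$. The saving $\gamma$ is small, and we have not tried to optimize it. What the theorem establishes is that the hashing exponent is not the true exponent of these problems anywhere in this range. Table~\ref{tab:bounds} summarizes the bounds.

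\begin{table}[ht]
\begin{center}
\begin{tabular}{|l||l|l|l|}
\hline
\textbf{Metric} & \textbf{Factor} & \textbf{Exponent} & \textbf{From}\\
\hline
$L^0,L^1$ & every $c>1$ & $1+1/(2c-1)$ & \cite{AR15}\\
$L^2$ & every $c>1$ & $1+1/(2c^2-1)$ & \cite{AR15}\\
$L^0,L^1,L^2$ & $c=1+\epsilon$, $\epsilon\to0$ & $2-\widetilde\Omega(\epsilon^{1/3})$ & \cite{ACW16}\\
$L^0,L^1$ & every $1<c<3/2$ & less than $1+1/(2c-1)$ & This paper\\
$L^2$ & every $1<c<\sqrt{3/2}$ & less than $1+1/(2c^2-1)$ & This paper\\
\hline
\end{tabular}
\end{center}
\caption{Worst-Case Exponents for $c$-Approximate \closest and \bcp (using $\omega\le 9/4$)}
\label{tab:bounds}
\end{table}

\subsection{Related Works}
\label{sec:related}

Locality-sensitive hashing is due to Indyk and Motwani \cite{IM98}, and the exponent $1+1/c^2$ for $L^2$ to Andoni and Indyk \cite{AI06}. Dubiner \cite{Dub10} obtained the exponent $2/(1+\kappa)$ for random inputs, and \cite{AR15} matched it in the worst case. We use two tools from this line of work. The strategy of removing dense clusters and hashing the rest comes from \cite{AR15,ALRW17}, and Section~\ref{sec:general} is a version of that recursion which keeps track of where it has slack. Hashing by products of spherical caps appears in \cite{BDGL16,ALRW17,Chr17}.

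G.~Valiant \cite{Val15} first used matrix multiplication for the light bulb problem and for $(1+\epsilon)$-approximate \closest. Karppa, Kaski, and Kohonen \cite{KKK18} obtained the exponent $2\omega/3$ for outlier correlations, and Alman \cite{Alm19} gave a simpler algorithm for the light bulb problem. Our Lemma~\ref{lem:mm} is a variant of their results. Alman and Zhang \cite{AZ23} combined hashing with matrix multiplication and more general tensors on random inputs, and Alman, Andoni, and Zhang \cite{AAZ24} studied the closest pair of random points. The best published worst-case bound as $c\to1$ is that of Alman, Chan, and Williams \cite{ACW16}.

On the hardness side, Rubinstein \cite{R18} showed under OVH that the exponent of $c$-approximate \bcp tends to $2$ as $c\to1$. So the exponent $2\omega/3$ of near-orthogonal instances should not be expected for all inputs and all $c$. Karthik and Manurangsi \cite{KM19} extended the approach of \cite{DKL18} to $p\le2$. They proved nearly quadratic hardness of exact \closest in polylogarithmic dimension, and a lower bound of $n^{1.5-\epsilon}$ for $c$-approximation with $c=c(\epsilon)>1$. Our results are unconditional.

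\section{Preliminaries}
\label{sec:prelim}

\paragraph{Model.}
We work on a real RAM that evaluates elementary functions and samples from uniform, Gaussian and stable distributions at unit cost. The notation $\widetilde O$ hides factors polylogarithmic in $nd$, and ``with high probability'' means with probability $1-O(1/n)$. We assume that $n$ is large enough in terms of all constants. The exponent $\omega\ge2$ is the same over $\mathbb{Q}$ and $\mathbb{C}$, and two $Q\times Q$ integer matrices with polynomially bounded entries can be multiplied in time $Q^{\omega+o(1)}$; see \cite{BCS97}.

\paragraph{Near Neighbors on the Sphere.}
Let $\beta<\alpha\le1$ be real numbers. An instance of $\near(\alpha,\beta)$ consists of two lists $A,B$ of at most $n$ unit vectors in $\reals^d$. A pair $(a,b)\in A\times B$ is \emph{close} if $\ip ab\ge\alpha$ and \emph{valid} if $\ip ab>\beta$. An algorithm \emph{answers} $a\in A$ by reporting a valid pair $(a,b)$. It may report only valid pairs, at most one for each $a$. It must answer each $a$ that belongs to a close pair with probability at least $1/2$. We write
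\[
\gap(\alpha,\beta)=\frac{\alpha-\beta}{1-\beta}\in(0,1],\qquad \mu(\alpha)=\frac{2}{1+\alpha}.
\]

\paragraph{Filters.}
For $s\ge2$, a \emph{filter of strength $s$} is the random set $F=\{x:\ip gx\ge\sqrt{2\ln s}\}$, where $g$ is a standard Gaussian vector. The following estimates are standard.

\begin{lemma}[Filter Estimates]
\label{lem:filter}
There is a function $\ell(s)=e^{O(\sqrt{\ln s})}$ such that the following hold for a filter $F$ of strength $s$ and all unit vectors $x,y,z$.
\begin{enumerate}
\item $\Pr[x\in F]\le1/s$.
\item If $\ip xy\le\alpha$, where $\alpha>-1$, then $\Pr[x,y\in F]\le s^{-\mu(\alpha)}$.
\item If $\ip xy\ge\alpha\ge0$, then $\Pr[x,y\in F]\ge s^{-\mu(\alpha)}/\ell(s)$.
\item If $\ip xy\ge0$ and $\ip zx,\ip zy\le\nu$, where $\nu\ge0$, then $\Pr[z\in F\mid x,y\in F]\le\ell(s)\,s^{-1+4\nu}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t=\sqrt{2\ln s}$. Suppose that $w=\sum_i c_ix_i$ with all $c_i>0$. If every $x_i$ lies in $F$, then $\ip gw\ge t\sum_i c_i$. The Gaussian tail bound therefore gives
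\begin{equation}
\label{eq:tail}
\Pr[\text{every }x_i\in F]\le s^{-(\sum_i c_i)^2/\|w\|_2^2},
\end{equation}
where the right-hand side is read as $0$ if $w=0$. The first two items follow by taking $w=x$ and $w=x+y$.

Since $\mu$ is decreasing, for the third item we may assume that $\ip xy=\alpha$. Write $\ip gx=q_+U+q_-V$ and $\ip gy=q_+U-q_-V$, where $q_\pm=\sqrt{(1\pm\alpha)/2}$ and $U,V$ are independent standard Gaussians. Both points lie in $F$ if $|V|\le1$ and $0\le U-(t+1)/q_+\le1$. As $q_+\ge1/\sqrt2$, this has probability at least $e^{-t^2/(2q_+^2)-O(t)}=s^{-\mu(\alpha)}e^{-O(t)}$, with an absolute constant in the $O(t)$.

For the last item, let $\mu=\mu(\ip xy)\in[1,2]$ and $w=\frac\mu2(x+y)+z$. The coefficients sum to $\mu+1$, and $\|w\|_2^2\le\mu+1+4\nu$. Since $(\mu+1)^2/(\mu+1+4\nu)\ge\mu+1-4\nu$, Eq.~\eqref{eq:tail} gives $\Pr[x,y,z\in F]\le s^{-\mu-1+4\nu}$. Now divide by the bound in the third item.
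\end{proof}

\section{Outlier Detection via Matrix Multiplication}
\label{sec:mm}

The algorithm in this section follows \cite{Val15,KKK18,Alm19}. We give a proof because we need real vectors and make no promise about the other pairs of an accepting instance.

\begin{lemma}
\label{lem:mm}
For every $\kappa\in(0,1)$ and $\lambda>2\omega/3$, there is $\tau\in(0,\kappa)$ such that $\outlier(\kappa,\tau)$ has exponent $\lambda$.
\end{lemma}
\begin{proof}
Let $\psi(t)=\frac2\pi\arcsin t$. For unit vectors $x,y$ and a standard Gaussian vector $g$, the product $\sgn\ip gx\cdot\sgn\ip gy$ has expectation $\psi(\ip xy)$; see \cite{Cha02}. Fix $\sigma\in(0,1/3)$ with $2\omega/(3-3\sigma)<\lambda$, and define $\tau$ by $\psi(\tau)=\psi(\kappa)^{1/\sigma}$. Let $Q$ be the least integer such that $Q^2G\ge n$, where $G=\lfloor Q^{1-3\sigma}\rfloor$. Let $k=O(\log Q)$ be the least integer such that $\psi(\tau)^k\le Q^{-1/2}$. Then
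\[
Q=\Theta\big(n^{1/(3-3\sigma)}\big),\qquad \psi(\kappa)^k\ge\psi(\kappa)\,Q^{-\sigma/2}.
\]

Map each input vector $x$ to $\hat x\in\{-1,1\}^Q$ by $\hat x_i=\prod_{j=1}^k\sgn\ip{g_{ij}}x$, using independent Gaussian vectors $g_{ij}$. By Hoeffding's inequality, with probability $1-o(1)$ each of the at most $Q^6$ inner products $\ip{\hat a}{\hat b}$ is within $\sqrt Q\ln Q$ of its mean $Q\,\psi(\ip ab)^k$. Condition on this event. Then
\[
|\ip ab|\le\tau\ \Longrightarrow\ |\ip{\hat a}{\hat b}|\le2\sqrt Q\ln Q,
\qquad
\ip ab\ge\kappa\ \Longrightarrow\ \ip{\hat a}{\hat b}\ge Q^{1-\sigma}.
\]

Split the lists into groups $A_1,\dots,A_{Q^2}$ and $B_1,\dots,B_{Q^2}$ of size at most $G$. In one \emph{round}, we draw independent signs $\varsigma_a,\varsigma_b\in\{-1,1\}$ for all entries of the two lists and compute all the numbers
\[
Z_{ij}=\sum_{a\in A_i,\ b\in B_j}\varsigma_a\varsigma_b\,\ip{\hat a}{\hat b}^2
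=\Big\langle\sum_{a\in A_i}\varsigma_a\,\hat a\otimes\hat a,\ \sum_{b\in B_j}\varsigma_b\,\hat b\otimes\hat b\Big\rangle.
\]
We say that $(i,j)$ \emph{fires} if $|Z_{ij}|\ge Q^{2-2\sigma}$.

In a rejecting instance, $\E[Z_{ij}^2]=\sum_{a,b}\ip{\hat a}{\hat b}^4\le16G^2Q^2\ln^4Q$. So each $(i,j)$ fires with probability at most $16Q^{-2\sigma}\ln^4Q\le1/16$.

Suppose instead that $\ip ab\ge\kappa$ for some $a\in A_i$ and $b\in B_j$. Fix all signs except $\varsigma_a$ and $\varsigma_b$. The average of $\varsigma_a\varsigma_bZ_{ij}$ over the four remaining choices is $\ip{\hat a}{\hat b}^2\ge Q^{2-2\sigma}$. So $(i,j)$ fires with probability at least $1/4$.

We run $O(\log Q)$ rounds and accept if some $(i,j)$ fires in at least one eighth of them. By Chernoff's bound and a union bound, the answer is correct with probability $1-o(1)$.

Computing the vectors $\hat x$ takes time $O(nQkd)\le Q^{4+o(1)}d$. In a round, each of the $2Q^2$ group sums is a product of a $Q\times G$ matrix and a $G\times Q$ matrix, with $G\le Q$. All the $Z_{ij}$ then come from one product of two $Q^2\times Q^2$ matrices. Since $\omega\ge2$, the total time is $Q^{2\omega+o(1)}d=O(n^\lambda d)$.
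\end{proof}

\section{Near Neighbors with a Threshold Close to Zero}
\label{sec:tight}

We now pass from the two-sided promise of $\outlier$ to the one-sided problem $\near(\kappa,\beta_0)$, for a small constant $\beta_0>0$. An instance of the latter may have any number of valid pairs and any number of very negative pairs.

\begin{theorem}
\label{thm:tight}
Let $0<\tau<\kappa<1$, and suppose that $\outlier(\kappa,\tau)$ has exponent less than $\mu(\kappa)$. Then there is $\beta_0\in(0,\kappa)$ such that $\near(\kappa,\beta_0)$ has exponent less than $\mu(\kappa)$.
\end{theorem}
\begin{proof}
Write $\mu=\mu(\kappa)\in(1,2)$, and let $\lambda<\mu$ be the assumed exponent. We may assume that $\lambda\ge1$ and $\tau\le1/2$. We may also assume that the algorithm for $\outlier$ halts within its time bound on inputs that violate the promise. Set
\[
\delta=\frac{\min\{\tau,\mu-1\}}4,\qquad \beta_0=\frac{\delta(\mu-\lambda)}4,\qquad J=\lceil2/\delta\rceil,
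\]
\[
m=\lceil n^\delta\rceil,\qquad S=n^{1-\delta},\qquad s=S^{1/J}.
\]
Note that $\beta_0\le\delta/4<\tau$. We prove that $\near(\kappa,\beta_0)$ has exponent $\mu-2\beta_0$.

\paragraph{The algorithm.}
\begin{enumerate}
\item Draw $J$ independent families, each of $K_1=\lceil\ell(s)s^\mu\ln(10J)\rceil$ independent filters of strength $s$. A \emph{bucket} $u$ is a choice of one filter from each family, so there are $K=K_1^J=n^{(1-\delta)\mu+o(1)}$ buckets. List the sets $A_u\subseteq A$ and $B_u\subseteq B$ of points that lie in all the filters of $u$. A \emph{collision} is a triple $(a,b,u)$ with $a\in A_u$ and $b\in B_u$. We call it valid if $(a,b)$ is valid.
\item For each $a\in A$ that is in some collision, sample $\lceil3m^3\ln n\rceil$ of its collisions uniformly and independently. If one of them is valid, answer $a$ and delete it from all buckets.
\item Split each $A_u$ and each $B_u$ into the least possible number of parts of size at most $m$. A \emph{block} consists of a part of $A_u$ and a part of $B_u$, for the same $u$. Run the algorithm for $\outlier(\kappa,\tau)$ on each block, with its error reduced to $n^{-3}$ by repetition. If it accepts, examine all pairs of the block and answer every point that has a valid partner there.
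\end{enumerate}
The algorithm is stopped if it exceeds the time bound derived below.

\paragraph{Counting collisions.}
The $J$ filters of a fixed bucket are independent. By Lemma~\ref{lem:filter}, a point lies in a fixed bucket with probability at most $1/S$. Two points with inner product at most $\alpha$ both lie in it with probability at most $S^{-\mu(\alpha)}\le S^{-2+2\alpha}$. Consider three quantities, all measured before Step~2:
\begin{itemize}
\item the total bucket size $I=\sum_u(|A_u|+|B_u|)$,
\item the number $C_0$ of collisions that are not valid, and
\item the number $C_-$ of collisions with $\ip ab<-\tau$.
\end{itemize}
Since $n/S\le m$, we have
\[
\E[I]\le2Km,\qquad \E[C_0]\le Km^2n^{2\beta_0},\qquad \E[C_-]\le Km^2S^{-2\tau}=O(K/m).
\]
The last estimate uses $2\tau(1-\delta)\ge3\delta$. By Markov's inequality, with probability at least $0.9$ each of the three quantities is at most $30$ times its bound. Assume that this happens.

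With probability at least $1-n^{-2}$, Step~2 deletes every point at least an $m^{-3}$ fraction of whose collisions are valid. Assume this too. As $m\ge2$, at most $2C_0$ collisions remain after Step~2, and at most $2C_0/m^3$ of them are valid.

\paragraph{Running time.}
Let
\[
W=Km^\lambda n^{2\beta_0}=n^{\mu-\delta(\mu-\lambda)+2\beta_0+o(1)}=n^{\mu-2\beta_0+o(1)}.
\]
In the estimates below we omit factors $n^{o(1)}d^{O(1)}$.

In Step~1, we test every point against every filter, in time $nK_1\le n^{1+\delta+o(1)}$. The buckets containing a point form a Cartesian product of $J$ known lists, so all buckets can be filled in time $O(K+I)=O(W)$.

In Step~2, we sample a collision of $a$ by choosing one of its buckets $u$ with probability proportional to $|B_u|$ and then a uniform point of $B_u$. This step takes time $O(I+n^{1+3\delta})$, and $1+3\delta\le\mu-2\beta_0$ by the choice of $\delta$.

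The number of blocks in Step~3 is
\[
\sum_u\Big\lceil\frac{|A_u|}m\Big\rceil\Big\lceil\frac{|B_u|}m\Big\rceil\le\frac{2C_0}{m^2}+\frac Im+K=O(Kn^{2\beta_0}).
\]
So the calls to $\outlier$ take time $O(W)$. There are at most $n^2$ calls, and with probability $1-O(1/n)$ none of them errs. In that case every accepted block contains a pair with $|\ip ab|>\tau$. Such a pair is either valid, because $\tau>\beta_0$, or has inner product less than $-\tau$. Different blocks contain different collisions. Hence the number of accepted blocks is at most
\[
2C_0/m^3+C_-=O(Kn^{2\beta_0}/m).
\]
Examining them takes time $O(Kmn^{2\beta_0})=O(W)$.

\paragraph{Correctness.}
Let $(a,b)$ be a close pair. By Lemma~\ref{lem:filter}, the probability that a given family has no filter containing both points is at most $1/(10J)$. So they share a bucket with probability at least $0.9$. If $a$ is not answered in Step~2, then $a$ and $b$ lie in a common block. This block is accepted, and $a$ is answered in Step~3. All the events assumed above hold together with probability at least $0.8-o(1)>1/2$.
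\end{proof}

\section{Near Neighbors with Arbitrary Thresholds}
\label{sec:general}

In this section, we show that a saving for thresholds close to zero gives a saving for all thresholds with about the same relative gap.

\begin{theorem}
\label{thm:general}
Let $0<\beta_0<\kappa<1$, and suppose that $\near(\kappa,\beta_0)$ has exponent less than $\mu(\kappa)$. Then there are $\kappa_0\in(0,\kappa)$ and $E<\mu(\kappa)$ such that $\near(\alpha,\beta)$ has exponent $E$ for all constants $\beta<\alpha\le1$ with $\gap(\alpha,\beta)\ge\kappa_0$.
\end{theorem}

\subsection{Changing the Thresholds}
\label{sec:maps}

We use two transformations of an instance. Each of them maps close pairs to close pairs, and maps only valid pairs to valid pairs. We call a transformation with these two properties \emph{sound}.

\begin{lemma}[Lifting]
\label{lem:lift}
If $\beta\le\beta_0<1$, then there is a sound transformation from $\near(\alpha,\beta)$ to $\near(\alpha',\beta_0)$, where $\alpha'=\beta_0+(1-\beta_0)\gap(\alpha,\beta)$.
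\end{lemma}
\begin{proof}
Let $w=(1-\beta_0)/(1-\beta)\in(0,1]$, and map each vector $x$ to $(\sqrt w\,x,\sqrt{1-w})$. An inner product $t$ becomes $1-w(1-t)$. This is an increasing function that sends $\beta$ to $\beta_0$ and $\alpha$ to $\alpha'$.
\end{proof}

For the second transformation, let $\xi>0$ be the reciprocal of an integer. Partition $[-1,1]$ into $2/\xi$ intervals of length $\xi$. For such an interval $I$, let $h_I$ be its endpoint of smaller absolute value, so that $|h_I|\le1-\xi$. Given a unit vector $u$ and two intervals $I,I'$, the corresponding \emph{slice} consists of the lists
\[
\{a\in A:\ip au\in I\}\qquad\text{and}\qquad\{b\in B:\ip bu\in I'\}.
\]

\begin{lemma}[Slicing]
\label{lem:slice}
Suppose that $\alpha-\beta>4\xi$. Write $h=h_I$ and $h'=h_{I'}$, and let
\[
R=\sqrt{(1-h^2)(1-h'^2)},\qquad \alpha'=\frac{\alpha-hh'-2\xi}R,\qquad \beta'=\frac{\beta-hh'+2\xi}R.
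\]
If $\alpha'>1$, then the slice has no close pair. Otherwise, there is a sound transformation from the slice to an instance of $\near(\alpha',\beta')$ in dimension $d+2$, and
\[
\alpha'-\beta'=\frac{\alpha-\beta-4\xi}R,\qquad
\gap(\alpha',\beta')\ge\Big(1-\frac{4\xi}{\alpha-\beta}\Big)\gap(\alpha,\beta).
\]
\end{lemma}
\begin{proof}
Map the points of the slice to
\[
a'=\Big(\frac{a-\ip au\,u}{\sqrt{1-h^2}},\ *,\ 0\Big),\qquad
b'=\Big(\frac{b-\ip bu\,u}{\sqrt{1-h'^2}},\ 0,\ *\Big).
\]
The entries marked $*$ are chosen to make these unit vectors. This is possible because $|h|\le|\ip au|$ and $|h'|\le|\ip bu|$. We have
\[
R\,\ip{a'}{b'}=\ip ab-\ip au\ip bu,\qquad |\ip au\ip bu-hh'|\le2\xi.
\]
So $\ip ab\ge\alpha$ implies $\ip{a'}{b'}\ge\alpha'$, and $\ip{a'}{b'}>\beta'$ implies $\ip ab>\beta$. This proves soundness and the claim about $\alpha'>1$.

The formula for $\alpha'-\beta'$ is immediate. By the Cauchy--Schwarz inequality, $R+hh'\le1$. Therefore
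\[
0<1-\beta'=\frac{R+hh'-\beta-2\xi}R\le\frac{1-\beta}R,
\]
which gives the bound on the relative gap.
\end{proof}

\subsection{The Recursion}
\label{sec:recursion}

\paragraph{Constants.}
Since $\beta_0+(1-\beta_0)\kappa>\kappa$, we can fix $\kappa_1\in(0,\kappa)$ such that
\[
\alpha_1:=\beta_0+(1-\beta_0)\kappa_1>\kappa.
\]
Let $\kappa_0=(\kappa+\kappa_1)/2$. Fix $\nu\in(0,1/10)$ such that $\mu(\alpha_1)/(1-5\nu)<\mu(\kappa)$. Fix $E_0<E<\mu(\kappa)$, where $E_0$ is larger than both $\mu(\alpha_1)/(1-5\nu)$ and the assumed exponent of $\near(\kappa,\beta_0)$. In particular, $E_0>1$. None of these constants depends on the thresholds of the input.

Now let the input thresholds have relative gap at least $\kappa_0$ and difference $\Delta>0$. Put $\theta=(1-\nu^2/4)^{-1/4}>1$, and fix an integer $L\ge1$ with $\theta^L\Delta>1$. Choose $\xi\le\nu/2$, the reciprocal of an integer, so small that
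\begin{equation}
\label{eq:xi}
1-\frac{4\xi}\Delta\ge\max\big\{\theta^{-1},\ (\kappa_1/\kappa_0)^{1/L}\big\}.
\end{equation}
Finally, set
\[
\epsilon=\frac{E-E_0}{L+2},\qquad s=n^\epsilon,\qquad K=\big\lceil2\ell(s)\,s^{\mu(\alpha_1)}\ln n\big\rceil.
\]
Call a slice \emph{heavy} if at least one of its two intervals contains a number that is at least $\nu$. That interval has $h_I\ge\nu/2$, so a heavy slice has $1/R\ge\theta^2$.

\paragraph{The procedure.}
The procedure $\search(A,B,\alpha,\beta,N)$ receives lists of size at most $N$. The first call has $N=n$. The values of $n$, $s$ and $K$ stay fixed throughout.
\begin{enumerate}
\item If $N\le s$, examine all pairs and return.
\item If $\beta\le\beta_0$, apply Lemma~\ref{lem:lift}. Run the algorithm for $\near(\kappa,\beta_0)$ on the result $\lceil\log_2n\rceil$ times, and return.
\item Sample $\lceil2s\ln n\rceil$ \emph{centers} uniformly and independently from the entries of the two lists. For each center $u$ and each heavy slice with respect to $u$ that has $\alpha'\le1$, apply Lemma~\ref{lem:slice}. Call $\search$ on the result, with thresholds $\alpha',\beta'$ and the same $N$.
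\item Delete every point that has inner product at least $\nu$ with some center.
\item Let $N'=N/s^{1-5\nu}$, and draw $K$ independent filters of strength $s$. For each filter that contains at most $N'$ of the remaining points, call $\search$ on those points, with the same thresholds and with $N'$ in place of $N$.
\end{enumerate}
A pair found by a recursive call is reported as the corresponding pair of input points.

\subsection{Analysis}
\label{sec:analysis}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The \emph{level} of a call is the number of slicing steps (Step~3) on the path that leads to it. We claim that every call has level $j\le L$ and satisfies
\begin{equation}
\label{eq:invariant}
\alpha-\beta\ge\theta^j\Delta,\qquad \gap(\alpha,\beta)\ge\kappa_0(\kappa_1/\kappa_0)^{j/L}\ge\kappa_1.
\end{equation}
This holds for the first call, and Step~5 does not change the thresholds. In Step~3 we have $\alpha-\beta\ge\Delta$, so the claim passes from level $j<L$ to level $j+1$ by Lemma~\ref{lem:slice}, Eq.~\eqref{eq:xi} and $1/R\ge\theta^2$. A call of level $L$ has $\alpha-\beta>1$ and hence $\beta<0$, so it returns in Step~1 or Step~2. This proves the claim.

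Each use of Step~5 divides $N$ by at least $n^{\epsilon/2}$. Hence the recursion has constant depth.

\paragraph{Correctness.}
By soundness, only valid pairs are reported. Fix a close pair $(a,b)$ of some call. We show that, except with probability $O(1/n)$, either the call answers $a$ itself or it passes $(a,b)$ as a close pair to one of its recursive calls. As the depth is constant, this suffices.

The claim is clear in Step~1. In Step~2, Eq.~\eqref{eq:invariant} shows that the lifted pair has inner product at least $\alpha_1>\kappa$. So $a$ is answered with probability at least $1-1/n$.

Suppose now that the call reaches Step~3, so that $\beta>\beta_0$. By Eq.~\eqref{eq:invariant},
\[
\ip ab\ge\alpha=\beta+(1-\beta)\gap(\alpha,\beta)\ge\alpha_1.
\]
If $a$ or $b$ is deleted because of a center $u$, then the slice with respect to $u$ that contains $(a,b)$ is heavy. It has $\alpha'\le1$ by Lemma~\ref{lem:slice}, so the pair is passed on in Step~3.

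Say that two entries of the lists, in the same list or not, are \emph{neighbors} if their inner product is at least $\nu$. Every entry is its own neighbor, and there are at most $2N$ entries. A point with at least $N/s$ neighbors therefore survives Step~4 with probability at most $(1-1/(2s))^{2s\ln n}\le1/n$. So it remains to treat the case in which $a$ and $b$ both survive and each has fewer than $N/s$ neighbors.

Consider one filter $F$ of Step~5. By Lemma~\ref{lem:filter}, it contains $a$ and $b$ with probability at least $s^{-\mu(\alpha_1)}/\ell(s)$. Condition on this event. We count the neighbors of $a$ and $b$ in full and apply the last item of Lemma~\ref{lem:filter} to all other points. The expected number of remaining points in $F$ is then at most
\[
\frac{2N}s+2N\ell(s)\,s^{-1+4\nu}\le\frac{N'}2,
\]
because $\ell(s)=s^{o(1)}$. By Markov's inequality, $F$ passes $(a,b)$ on with probability at least $s^{-\mu(\alpha_1)}/(2\ell(s))$. By the choice of $K$, all $K$ filters fail to do so with probability at most $1/n$.

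\paragraph{Running time.}
A call reached by $i$ uses of Step~5 has size bound $N_i=n/s^{i(1-5\nu)}$, and $N_i\ge1$ because Step~5 is used only when $N>s$. Step~3 makes $O(s\log n)$ recursive calls, and Step~5 makes at most $K$. Since the depth is constant and $\mu(\alpha_1)\le(1-5\nu)E_0$, the number of calls with size bound $N_i$ is at most
\[
n^{o(1)}\,s^L\,s^{i\mu(\alpha_1)}\le n^{o(1)}\,s^L\,(n/N_i)^{E_0}.
\]

We now bound the work inside one such call, omitting factors $n^{o(1)}d^{O(1)}$. Step~1 costs $O(s^2)$, Step~2 costs $O(N_i^{E_0})$, and Steps~3 to~5 cost $O(N_i(s+K))$. Each of these is $O(s^2N_i^{E_0})$. Summing over the constantly many values of $i$, the total time is
\[
n^{E_0+o(1)}\,s^{L+2}\,d^{O(1)}=n^{E+o(1)}d^{O(1)}.\qedhere
\]
\end{proof}

\section{Fine-Grained Complexity of \closest in $L^p$}
\label{sec:lp}

It remains to move from the $L^p$-metric to the sphere. We use random Fourier features \cite{RR07} with stable distributions, as in \cite{Ind06}. For $p\in[1,2]$, a \emph{$p$-stable variable} is a real random variable $Z$ with $\E[e^{\mathrm{i}tZ}]=e^{-|t|^p}$. It has bounded density and satisfies $\Pr[|Z|>t]=O(1/t)$. If $z$ is a vector of independent $p$-stable variables, then $\ip zx$ is distributed as $\|x\|_p\,Z$.

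\subsection{Embedding into the Sphere}

\begin{lemma}
\label{lem:embed}
Let $\eta,\zeta>0$ be constants and let $r>0$. In time $\widetilde O(nd)$, one can map $n$ points of the $L^p$-metric to unit vectors $f(x)$ of dimension $O(\log^2n)$ so that, with high probability, all pairs $x,y$ satisfy
\[
\Big|\ip{f(x)}{f(y)}-\exp\big(-\eta(\|x-y\|_p/r)^{\bar p}\big)\Big|\le\zeta.
\]
\end{lemma}
\begin{proof}
We define a random phase $\varphi(x)$. For $p\ge1$, let $\varphi(x)=\eta^{1/p}\ip zx/r$, with $z$ as above. For $p=0$, select each coordinate independently with probability $1-e^{-\eta/r}$. Give each pair of a coordinate $i$ and a symbol $v$ an independent uniform angle $\vartheta_{i,v}$, and let $\varphi(x)$ be the sum of $\vartheta_{i,x_i}$ over the selected coordinates. In both cases,
\[
\E\big[\cos(\varphi(x)-\varphi(y))\big]=\exp\big(-\eta(\|x-y\|_p/r)^{\bar p}\big).
\]
Take $D=\lceil\log^2n\rceil$ independent phases and let $f(x)=D^{-1/2}(\cos\varphi_j(x),\sin\varphi_j(x))_{j\le D}$. Then $\ip{f(x)}{f(y)}$ is the average of the $D$ values $\cos(\varphi_j(x)-\varphi_j(y))$. The lemma follows from Hoeffding's inequality and a union bound.
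\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Recall that $\kappa=1-c^{-\bar p}$, so $\mu(\kappa)=1+\rho_p(c)$. Theorems~\ref{thm:tight} and~\ref{thm:general} give constants $\kappa_0<\kappa$ and $E<1+\rho_p(c)$. Fix $\gamma>0$ with $E<1+\rho_p(c)-\gamma$, and fix $c_1\in(1,c)$ with $1-c_1^{-\bar p}>\kappa_0$.

\paragraph{A fixed radius.}
Let $\alpha=e^{-\eta}-\zeta$ and $\beta=e^{-\eta c_1^{\bar p}}+\zeta$, where $\zeta=\eta^2$. As $\eta\to0$, the relative gap of these thresholds tends to $1-c_1^{-\bar p}$. So we can fix a constant $\eta>0$ with $\gap(\alpha,\beta)\ge\kappa_0$.

Given $r>0$, apply Lemma~\ref{lem:embed} and regard the red and blue points as an instance of $\near(\alpha,\beta)$. Every red-blue pair at distance at most $r$ becomes close, and every valid pair comes from points at distance less than $c_1r$. Run the algorithm of Theorem~\ref{thm:general} $O(\log n)$ times. With high probability, every red point that has a blue point within distance $r$ receives one within distance $c_1r$. The dimension is polylogarithmic, so the time is $\widetilde O(nd)+n^{E+o(1)}$.

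\paragraph{Finding the radius.}
Let $r^*$ be the least red-blue distance. We detect the case $r^*=0$ by sorting, so assume that $r^*>0$. For $p=0$, we know that $r^*\in[1,d]$. For $p\ge1$, project all points onto one $p$-stable vector and find the least red-blue distance $r_0$ on the line by sorting. With high probability, no distance changes by more than a factor of $n^{10}$, so $r^*\in[r_0n^{-10},r_0n^{10}]$.

In either case, a geometric sequence of $O(\log(nd))$ radii with ratio $c/c_1$ contains some $r$ with $r^*\le r\le(c/c_1)r^*$. We run the fixed-radius algorithm for all these radii and return the closest pair found. With high probability, its distance is at most $c_1r\le cr^*$. This solves \bcp.

For \closest, color the points at random $O(\log n)$ times and solve \bcp each time. With high probability, one of the colorings separates an optimal pair.

\paragraph{The converse.}
Suppose that $c$-approximate \bcp in $L^2$ has exponent $E'<1+\rho_2(c)=\mu(1-c^{-2})$. If $\kappa'>1-c^{-2}$ is close enough to $1-c^{-2}$, then $E'<\mu(\kappa')$. Choose $\tau$ with $0<\tau<1-c^2(1-\kappa')$.

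Given an instance of $\outlier(\kappa',\tau)$, compute a $c$-approximate closest red-blue pair, and accept if its inner product exceeds $\tau$. A rejecting instance has no such pair. In an accepting instance, the computed pair has squared distance at most $2c^2(1-\kappa')<2(1-\tau)$, so its inner product exceeds $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa=1-c^{-\bar p}$. Then
\[
\frac{2\omega}3<\frac2{1+\kappa}
\iff 2-c^{-\bar p}<\frac3\omega
\iff c^{\bar p}<\frac\omega{2\omega-3}.
\]
So we can choose $\lambda$ strictly between $2\omega/3$ and $2/(1+\kappa)$. By Lemma~\ref{lem:mm}, $\outlier(\kappa,\tau)$ has exponent $\lambda$ for some $\tau>0$, and Theorem~\ref{thm:reduction} applies. The statement about batches of queries is the fixed-radius part of its proof.
\end{proof}

\section{Conclusion and Discussion}
\label{sec:conclusion}

We have shown that the exponent of optimal data-dependent hashing can be improved for approximate \closest and \bcp over an explicit range of approximation factors. We have also shown that any improvement on near-orthogonal instances, at any factor, carries over to all inputs.

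We were not able to cover every $c>1$. Even if $\omega=2$, Lemma~\ref{lem:mm} gives nothing beyond $\kappa=1/2$. By Theorem~\ref{thm:reduction}, the Euclidean bichromatic problem for large factors comes down to the following question.

\begin{question}
Is it true that for every $\kappa\in(0,1)$ there is $\tau>0$ such that $\outlier(\kappa,\tau)$ has exponent less than $2/(1+\kappa)$?
\end{question}

Our algorithm needs all the queries in advance, so it does not improve online near neighbor data structures. It also does not settle the question, left by \cite{DKL18,KM19}, of whether Euclidean \closest has a $(1+\epsilon)$-approximation in time $n^{2-\gamma}$ with $\gamma>0$ independent of $\epsilon$. That question remains open.

\end{document}
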